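\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hh}{\mathfrak h}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\normal}{\trianglelefteq}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\arccosh}{arccosh}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}

\begin{document}

\title[Subgroups of arbitrary Artin groups]{Subgroups of arbitrary Artin groups: negative curvature and acylindrical hyperbolicity}
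\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every subgroup of every Artin group is virtually a subdirect product of finitely many groups, each infinite cyclic or acylindrically hyperbolic. In particular, up to finite index, a non-cyclic subgroup is acylindrically hyperbolic unless it has two non-trivial normal subgroups with trivial intersection. This alternative was known for right-angled Artin groups (Minasyan and Osin) and for even Artin groups of FC-type (Lopez de Gamiz Zearra and Mart\'inez-P\'erez). Their Bass--Serre trees are replaced here by $\CAT(-1)$ spaces, built from complex hyperbolic geometry in spherical and Euclidean type and from real hyperbolic simplices otherwise.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finite simplicial graph with vertex set $S$, whose edges $\{a,b\}$ carry integer labels $m_{ab}\geq 2$. The associated Artin group is
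\[
A_\Gamma=\langle\, S\mid \underbrace{aba\cdots}_{m_{ab}}=\underbrace{bab\cdots}_{m_{ab}}\ \text{ for every edge }\{a,b\}\,\rangle .
\]
The subgroups of two families are well understood. For braid groups, the work of Ivanov \cite{Iv} and of Bestvina and Fujiwara \cite{BF} breaks a subgroup into abelian and acylindrically hyperbolic pieces. For right-angled Artin groups, Minasyan and Osin \cite{MO} showed that a non-cyclic subgroup is acylindrically hyperbolic unless it has two non-trivial normal subgroups that meet trivially. Lopez de Gamiz Zearra and Mart\'inez-P\'erez \cite{LM} extended this alternative to even Artin groups of FC-type. These arguments need a surface or a splitting, and a general Artin group comes with neither.

Beyond these families, the literature mostly concerns the ambient group. Acylindrical hyperbolicity of an irreducible Artin group modulo its centre has been proved in spherical type \cite{CW}, in Euclidean type \cite{Cal}, in dimension two \cite{Vas}, and when $\Gamma$ is not complete \cite{KO}. Our main result applies to all subgroups, finitely generated or not, of all Artin groups.

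\begin{theorem*}[Theorem \ref{main}]
Every subgroup of an Artin group has a finite index subgroup which is a subdirect product of finitely many groups, each of them infinite cyclic or acylindrically hyperbolic.
\end{theorem*}

Thus, at the price of a finite index, both hypotheses of \cite{LM} can be dropped.

\begin{corollary*}[Corollary \ref{alternative}]
Let $H$ be a subgroup of an Artin group which is not virtually cyclic. Then $H$ has a finite index subgroup $H_0$ such that either
\begin{itemize}
\item[(i)] $H_0$ has non-trivial normal subgroups $N_1,N_2$ with $N_1\cap N_2=1$; or
\item[(ii)] $H_0$ is acylindrically hyperbolic.
\end{itemize}
Only one of the two cases can occur for a given $H$.
\end{corollary*}

The theorem also contains the Tits alternative: a subgroup of an Artin group with no non-abelian free subgroup is virtually $\Z^k$.

Call an irreducible Artin group \emph{indefinite} if it is neither spherical nor Euclidean. For these groups we obtain an analogue of Ivanov's theorem on irreducible subgroups, with no passage to finite index.

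\begin{corollary*}[Corollary \ref{irreducible}]
Let $A_\Gamma$ be indefinite. A subgroup which normalizes no proper non-trivial parabolic subgroup is cyclic or acylindrically hyperbolic. In particular, $A_\Gamma$ is acylindrically hyperbolic.
\end{corollary*}

The proof is an induction that uses three families of $\CAT(-1)$ spaces. In spherical type we complete the universal cover of the complex hyperbolic structure of Couwenberg, Heckman and Looijenga \cite{CHL}. In Euclidean type we do the same with its toric analogue \cite{HL,Shen}. In indefinite type we metrize the Artin complex of \cite{CD,CMV} by compact hyperbolic simplices. For two-dimensional Artin groups of hyperbolic type, a different $\CAT(-1)$ complex was constructed by Martin and Przytycki \cite{MP}.

In all three cases the local curvature bound comes from Theorem \ref{ram}, which says that certain flat cones, infinitely branched along a reflection arrangement, are $\CAT(0)$. For the standard metric this is the conjecture of Allcock \cite{All} for finite Coxeter groups, and it implies the conjecture of Charney and Davis \cite{CD} that spherical Deligne complexes are $\CAT(1)$. Cases of small rank were proved in \cite{CD,Ch,GH,PP}, and Panov and Petrunin \cite{PP2} recently excluded geodesic loops for the braid arrangement. We move along the family of flat metrics of \cite{CHL} and show that, in suitable coordinates, the unit sphere shrinks monotonically to a point. Bowditch's theory of short loops \cite{Bow} then applies.

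The last step, in Section \ref{sec:subgroups}, follows the strategy of \cite{MO,LM}: one chooses a loxodromic element whose axis has the smallest possible pointwise stabilizer.

\section{Preliminaries}

\subsection{Artin groups}

Write $A=A_\Gamma$, let $W$ be the Coxeter group, and put $m_{ab}=\infty$ when $a\neq b$ are not adjacent. The kernel of $A\to W$ is the \emph{pure} Artin group. For $T\subseteq S$, the subgroup $A_T$ generated by $T$ is the Artin group of the induced subgraph, and $A_T\cap A_{T'}=A_{T\cap T'}$ \cite{vdL}. The conjugates of $A_T$ are the \emph{parabolic subgroups} of rank $|T|$. By a parabolic subgroup of the pure Artin group we mean its intersection with a parabolic subgroup of $A$.

Let $c_T$ be the symmetric matrix indexed by $T$ with zero diagonal and other entries $2\cos(\pi/m_{ab})$, and let $\lambda_T$ be its largest eigenvalue. The group $A_T$ is \emph{irreducible} when $c_T$ is an irreducible matrix, and \emph{spherical} when $\lambda_T<2$. An irreducible $A_T$ is \emph{Euclidean} if $\lambda_T=2$ and \emph{indefinite} if $\lambda_T>2$.

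\begin{theorem}\label{parabolic}
In any Artin group, the intersection of two parabolic subgroups is parabolic \cite{OA2}, and a parabolic subgroup contained in another one is a parabolic subgroup of it \cite{BP}. Artin groups are torsion-free \cite{OA1}.
\end{theorem}

In particular, ranks drop along strict inclusions of parabolic subgroups. The two statements taken from the preprints \cite{OA1,OA2} are only needed in spherical type, where they are due to \cite{CGGW} and \cite{Del}; see the comment after Lemma \ref{stabilizers}.

We will construct actions of the following kind.

\begin{definition}\label{def:stratified}
An isometric action of a group $G$ on a space $Z$ is \emph{stratified} if there is $n$ such that every $z\in Z$ is the centre of an open ball $B_z$ with these properties:
\begin{itemize}
\item $gB_z\cap B_z\neq\varnothing$ only for $g$ in the stabilizer $G_z$;
\item $G_z$ can be identified with an Artin group or a pure Artin group of rank at most $n$ so that, for each $y\in B_z$, the stabilizers of the points near $y$ are exactly the parabolic subgroups of $G_z$ contained in $G_y$.
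\end{itemize}
\end{definition}

\subsection{Short loops}

A loop is \emph{short} if its length is less than $2\pi$. It is \emph{shrinkable} if it is null-homotopic through loops whose lengths are bounded by a constant less than $2\pi$.

\begin{lemma}[Bowditch]\label{bowditch}
Let $Y$ be a complete, locally $\CAT(1)$ length space.
\begin{itemize}
\item[(i)] $Y$ is $\CAT(1)$ if and only if all short loops are shrinkable.
\item[(ii)] A shrinkable loop can be contracted through loops no longer than itself, and it is not a non-constant closed local geodesic.
\end{itemize}
\end{lemma}

\begin{proof}
The compact case is in \cite{Bow}, and (i) is the globalization theorem of \cite[Chapter 9]{AKP}. By the patchwork construction in the same chapter, a local geodesic of length less than $\pi$ deforms uniquely and continuously with its endpoints. Hence a path of length less than $\pi$ can be straightened to a local geodesic, by straightening longer and longer initial segments. This does not increase length and depends continuously on the path.

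Cut a short loop into two halves of equal length. The condition that both halves have the same straightening is open and closed along a homotopy of short loops, which we may take to be piecewise geodesic. It therefore holds for shrinkable loops, and this gives (ii).
\end{proof}

We will use (ii) as follows.
\begin{itemize}
\item[$(\star)$] Let two metrics as in the lemma be $K$-bi-Lipschitz. A loop which is shrinkable and has length less than $2\pi/K$ for one of them is shrinkable for the other.
\end{itemize}

\subsection{Dunkl systems}

Let $V$ be a Hermitian vector space of dimension $n$. Let $\mathcal H$ be a finite, essential, irreducible arrangement of linear hyperplanes $H=\ker\alpha_H$, with complement $M$. Let $P_H$ be the orthogonal projection onto $H^\perp$, and let $\kappa_H>0$ be weights with $\sum\kappa_HP_H=\Id$. In this paper a \emph{Dunkl system} is one of the following:
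\begin{itemize}
\item the complexified mirrors of an irreducible finite Coxeter group, with equal weights;
\item a \emph{Lauricella system}: $V=\C^{r+1}/\C(1,\dots,1)$ with the norm induced by $\sum\mu_i|z_i|^2$, where $\mu_i>0$ and $\sum\mu_i=1$, and the hyperplanes $z_i=z_j$ with weights $\mu_i+\mu_j$.
\end{itemize}
In both cases $\pi_1(M)$ is a pure spherical Artin group. The hyperplanes through a point $p\neq0$ split into irreducible components. The $j$-th component becomes a Dunkl system when its weights are divided by a suitable number $\kappa^{(j)}<1$.

For $x\in M$, $v,w\in V$ and $s\in\R$ put
\[
v\circ w=\sum_H\kappa_H\frac{\alpha_H(v)}{\alpha_H(x)}P_Hw,\qquad \nabla^s_vw=\partial_vw-s\,v\circ w .
\]
The Euler field $E(x)=x$ satisfies $E\circ v=v$, so $\nabla^sE=(1-s)\Id$.

\begin{theorem}\cite[Sections 2 and 3]{CHL}\label{CHL}
Let $n\geq2$. The connections $\nabla^s$ are flat and torsion-free. For some $\varepsilon>0$ there are $\nabla^s$-parallel Hermitian forms $h_s$ on $TM$, real analytic in $s\in[0,1+\varepsilon)$, such that $h_0$ is the given form and:
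\begin{itemize}
\item $h_s$ is positive definite for $s<1$;
\item $h_1$ is positive semidefinite with kernel $\C E$;
\item for $s>1$, $h_s$ has signature $(n-1,1)$ and $h_s(E,E)<0$.
\end{itemize}
\end{theorem}

For $n=1$ and $s<1$ we take $h_s=|x|^{-2s}|dx|^2$. Set
\[
g_s=(1-s)h_s,\qquad R=\frac{E}{1-s},\qquad N_s=g_s(R,R)=\frac{h_s(E,E)}{1-s}.
\]
For $s<1$ the metric $g_s$ is a flat K\"ahler cone metric with radial field $R$. It has a multivalued developing map $F\colon M\to\C^n$, homogeneous of degree $1-s$ and with unitary monodromy, such that $N_s=|F|^2$.

\section{Completions of Dunkl systems}

For $0\leq s<1$, let $X_s$ be the metric completion of the universal cover of $(M,g_s)$. It is the Euclidean cone over its unit sphere $Y_s=\{N_s=1\}$. This section is devoted to the following result.

\begin{theorem}\label{ram}
For every Dunkl system and every $0\leq s<1$, the space $X_s$ is $\CAT(0)$.
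\end{theorem}

\subsection{Local structure}

The next lemma is a version of the local decomposition theorems of \cite{CHL,dBP}. We prove it because we will also need it at the boundary of a torus.

\begin{lemma}\label{linearize}
Let $\nabla$ be a flat connection defined near $0\in\C^m$, away from finitely many linear hyperplanes $\ker\alpha_H$, by
\[
\nabla_vw=\partial_vw-\sum_H\frac{\alpha_H(v)\alpha_H(w)}{\alpha_H(x)}\,n_H(x)+b_x(v,w),
\]
where $n_H$ and $b$ are holomorphic and $b$ is symmetric. Let $\bar\nabla$ be obtained by replacing $n_H$ with $n_H(0)$ and $b$ with $0$. Suppose that the eigenvalues of $D=\sum\alpha_H\otimes n_H(0)$ lie in $[0,1)$. Then a germ of biholomorphism, tangent to the identity and preserving the polar hyperplanes, takes $\nabla$ to $\bar\nabla$. It depends analytically on parameters.
\end{lemma}

\begin{proof}
Write $\nabla=d-\Omega$. The connection $\bar\nabla$ is the limit of $\nabla$ under dilations, so it is flat. The contraction $\iota_E\Omega$ is holomorphic, with value $D$ at $0$. No two eigenvalues of $D$ differ by a non-zero integer. So the usual power series at a regular singular point gives a holomorphic gauge transformation $\Id+O(x)$ after which $\iota_E\Omega=D$. By flatness, the homogeneous part of degree $k$ of the new form is then an eigenvector of $\operatorname{ad}D$ with eigenvalue $k$, so it vanishes for $k\geq1$. Thus $\nabla$ is gauge equivalent to $\bar\nabla$.

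The $\bar\nabla$-parallel endomorphism $\Id-D$ therefore gives a holomorphic $\nabla$-parallel endomorphism $L$. Since $\nabla$ is torsion-free, $L$ is closed as a vector-valued $1$-form. In the new gauge let $L_k$, $k\geq 1$, be its homogeneous parts. By Cartan's formula, $\sum(k-D)^{-1}\iota_EL_k$ is a primitive. We obtain a holomorphic vector field $\zeta=E+O(|x|^2)$ with $\nabla\zeta=L$.

As $\nabla^2\zeta=0$, the flow of $\zeta$ preserves $\nabla$ and its poles. By Poincar\'e's theorem, a change of coordinates tangent to the identity turns $\zeta$ into $E$. In these coordinates $\nabla$ and its poles are invariant under dilations, so $\nabla=\bar\nabla$. Every step is analytic in parameters.
\end{proof}

Suppose that $\bar\nabla$ is the product of a trivial connection and of Dunkl connections with parameters in $(0,1)$. Rotating one Dunkl factor gives a loop whose holonomy is a scalar different from $1$ on that factor and the identity on the others. Hence the factors are orthogonal for every parallel Hermitian form. On each Dunkl factor such a form is unique up to a scalar. Indeed, a parallel endomorphism extends holomorphically over the generic points of the hyperplanes, hence everywhere. It is invariant under dilations, hence constant, and it commutes with all $P_H$.

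In particular, near each $p\in V\setminus\{0\}$ there are holomorphic coordinates $(u,x_1,\dots,x_k)$, analytic in $s$, in which
\begin{equation}\label{product}
\begin{aligned}
h_s&=h^0_s(du)+\sum c_j(s)\,g^{(j)},\\
N_s&=N_s^0(u)+(1-s)\sum c_j(s)\,N^{(j)}(x_j).
\end{aligned}
\end{equation}
Here $g^{(j)}$ and $N^{(j)}$ belong to the $j$-th component at $p$ with parameter $s\kappa^{(j)}$, the form $h^0_s$ is constant, $N_s^0$ is real analytic in $(s,u)$, and $c_j(s)>0$ for $0\leq s\leq1$. At a generic point of $H$ there is one factor, and $N^{(1)}$ is a multiple of $|x_1|^{2-2s\kappa_H}$.

Let $\delta(x)=\min_H|\alpha_H(x)|$ and let $\rho_s(x)$ be the $g_s$-distance from $x$ to the hyperplanes. Induction on $n$, using \eqref{product} and homogeneity, shows that $N_s$ is continuous and positive on $V\setminus\{0\}$ and that
\begin{equation}\label{bounds}
g_s\geq c\,g_0,\qquad c\,\delta\leq\rho_s\leq C\delta^{c}.
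\end{equation}
The constants $c,C>0$ are uniform on compact subsets of $[0,1)\times(V\setminus\{0\})$.

\subsection{An inequality along complex lines}

Given $x\in M$ and $v\in V$, write $N(t)=N_s(x+tv)$ for $t\in\C$. At $t=0$ we have
\[
N_{t\bar t}=g_s(v,v),\qquad N_{tt}=-s\,\partial N_s(v\circ v).
\]
The following inequality is the heart of the proof. The argument is modelled on the Hodge theory of the Euler transform, or middle convolution \cite{Katz}.

\begin{proposition}\label{inequality}
For $0<s<1$ we have $|N_{tt}|\leq\frac{s}{1-s}N_{t\bar t}$. Equivalently,
\[
|\partial N_s(v\circ v)|\leq\frac{g_s(v,v)}{1-s}.
\]
\end{proposition}

\begin{proof}
For $n=1$ there is equality. Let $n\geq2$. By continuity we may assume that $v\in M$ and that the line meets the hyperplanes at distinct points $t_H$. Write $F(t)=F(x+tv)$ and $f=|F'|^2=N_{t\bar t}$. Near $t_H$ the function $f$ is comparable to $|t-t_H|^{-2s\kappa_H}$. Near infinity $F'$ is $t^{-s}$ times a holomorphic function of $1/t$.

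We first show that, for $\tau$ different from all $t_H$,
\begin{equation}\label{fractional}
\lim_{r\to0}\int_{|t-\tau|>r}\bigl(f(t)-f(\tau)\bigr)\,|t-\tau|^{2s-4}\,dA(t)\leq0 .
\end{equation}
The form $\omega=(t-\tau)^{s-2}F'(t)\,dt$ takes values in a unitary local system on the plane punctured at $\tau$ and the $t_H$. It is square integrable away from $\tau$. Near $\tau$ it has a primitive
\[
\Phi=(t-\tau)^{s-1}\Bigl(\frac{F'(\tau)}{s-1}+O(t-\tau)\Bigr).
\]
Let $\chi$ be a cut-off function equal to $1$ near $\tau$. Then $\omega'=\omega-d(\chi\Phi)$ is closed and square integrable. Put $q(\eta)=\|\eta^{1,0}\|^2-\|\eta^{0,1}\|^2$; this is the intersection form $\frac i2\int\langle\eta\wedge\eta\rangle$. Stokes' theorem gives
\[
\int_{|t-\tau|>r}f(t)\,|t-\tau|^{2s-4}\,dA=q(\omega')+\frac{\pi f(\tau)}{1-s}\,r^{2s-2}+O(r^{2s}),
\]
so the limit in \eqref{fractional} is $q(\omega')$.

Let $\eta$ be the component of $\omega'$ orthogonal to the differentials of compactly supported sections. These differentials are $q$-orthogonal to closed forms, so $q(\eta)=q(\omega')$. The form $\eta$ is closed and coclosed, so $\eta^{1,0}$ is holomorphic. Write
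\[
\eta^{1,0}=(t-\tau)^{s-1}\,dF_{x+tv}\bigl(U(t)\bigr)\,dt,
\]
where $U$ is a single-valued holomorphic map from the punctured plane to $V$. By \eqref{bounds} and homogeneity,
\[
\int|t-\tau|^{2s-2}(1+|t|)^{-2s}\,|U(t)|^2\,dA<\infty .
\]
Convergence at the punctures makes $U$ entire, and convergence at infinity then forces $U=0$. Hence $q(\eta)\leq0$, which proves \eqref{fractional}.

The function $f$ is non-negative and lower semicontinuous, and it equals $+\infty$ at the $t_H$. So \eqref{fractional} says that $f$ is superharmonic of order $2-2s$ in the sense of M.~Riesz. By the Riesz decomposition theorem \cite[Chapter I, \S6]{Lan}, such a function is a constant plus the Riesz potential of a positive measure $m$. Since $f=O(|t|^{-2s})$ at infinity, the constant is zero and $m$ is finite:
\[
f(t)=\int|t-\tau|^{-2s}\,dm(\tau).
\]
It follows that
\[
N_{tt}=-\frac{s}{1-s}\int|t-\tau|^{-2s}\,\frac{\overline{t-\tau}}{t-\tau}\,dm(\tau).
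\]
Indeed, both sides have distributional $\bar t$-derivative $f_t$ and both tend to $0$ at infinity. Taking absolute values finishes the proof.
\end{proof}

Close to $s=1$ we need a better bound for \emph{horizontal} vectors, that is, those with $\partial N_s(v)=0$.

\begin{lemma}\label{horizontal}
Let $n\geq2$. There is $C$ such that $|\partial N_s(v\circ v)|\leq C\,g_s(v,v)$ for all $\frac12\leq s<1$ and all horizontal $v$.
\end{lemma}

\begin{proof}
Since $\partial N_s=h_s(\cdot,E)$, the function $N_1$ is constant. It is not zero. Otherwise $\lim_{s\to1}N_s/(1-s)$ would be a continuous function on $\mathbb P(V)$ with Levi form $h_1$, hence plurisubharmonic and non-constant.

By homogeneity and compactness we may work in one chart \eqref{product}. Let $g^\times=|du|^2+\sum g^{(j)}$; it dominates a multiple of $g_0$. The form $\vartheta=\partial N_s/(1-s)$ is bounded for $g^\times$, and $\vartheta(E)=N_s$ is bounded away from $0$. As $\ker h_1=\C E$, the form $h_s+|\vartheta|^2$ is uniformly comparable to $g^\times$. So $g_s(v,v)\geq c(1-s)g^\times(v,v)$ for horizontal $v$, and it suffices to prove $|N_{tt}|\leq C(1-s)g^\times(v,v)$.

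The term $N^0_s$ satisfies this bound because $N^0_1$ is constant. The second $t$-derivative of $N^{(j)}(x_j)$ is a sum of two terms. One is bounded by Proposition \ref{inequality} for the $j$-th factor. The other is $\partial N^{(j)}(\partial_v^2x_j)$, so we must bound the $g^\times$-norm of the holomorphic tensor $\partial^2x_j$.

Near a generic point of $H$, the metric $g^\times$ is comparable to $g_0+|\alpha_H|^{-2s\kappa_H}|d\alpha_H|^2$. The hyperplane $H$ is linear in both coordinate systems, so along $H$ the tensor sends pairs of vectors tangent to $H$ to vectors tangent to $H$. Its norm is therefore bounded there. Since $g^\times$ is flat, the norm is plurisubharmonic. By the maximum principle on small discs avoiding the intersections of hyperplanes, it is bounded near these intersections too, uniformly in $s$.
\end{proof}

\subsection{Shrinking the unit sphere}

\begin{proposition}\label{flow}
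Let $n\geq2$ and $0\leq s_0<1$. The spaces $Y_s$, $s_0\leq s<1$, can be identified so that their metrics $\hat g_s$ on the regular part satisfy
\[
-\frac{2}{1-s}\,\hat g_s\leq\partial_s\hat g_s\leq0
\qquad\text{and}\qquad \hat g_s\leq C(1-s)\,\hat g_{s_0}.
\]
\end{proposition}

\begin{proof}
Let $\psi=\partial_sN_s$, $\dot g=\partial_sg_s$ and $\xi=-\frac14\grad_{g_s}\psi$. Differentiating the identity
\[
\partial_v^2N_s+s\,dN_s(v\circ v)=\Hess N_s(v,v)=2g_s(v,v)
\]
with respect to $s$ gives
\begin{equation}\label{hessian}
\Hess\psi(v,v)=2\dot g(v,v)-2\Re\partial N_s(v\circ v).
\end{equation}
Hence $(\dot g+\mathcal L_\xi g_s)(v,v)=\Re\partial N_s(v\circ v)$. Differentiating $dN_s(E)=2(1-s)N_s$ gives $d\psi(R)=2\psi-2N_s/(1-s)$. Since $\grad N_s=2R$, we get $\psi+dN_s(\xi)=N_s/(1-s)$. Thus $(1-s)N_s$ is constant along the trajectories of the time-dependent field $\xi$.

\begin{claim}\label{complete}
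The trajectories of $\xi$ stay in $M$ for all $s\in[0,1)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{complete}]
Restrict $s$ to a compact interval. A trajectory then stays in a compact subset of $V\setminus\{0\}$, and all estimates below are made there.

Write $\dot g=g_s(B\,\cdot,\cdot)$. In flat unitary coordinates $B=J+J^*$, where $J=d(\partial_sF)(dF)^{-1}$ is holomorphic. So the largest eigenvalue of $-B$ is plurisubharmonic. Near a generic point of $H$, formula \eqref{product} shows that $B$ is $-2\kappa_H\log|\alpha_H|$ times an orthogonal projection, up to a bounded term. The maximum principle, used as in Lemma \ref{horizontal}, now gives $B\geq-C$ everywhere. The volume form of $g_s$ is a multiple of $\prod|\alpha_H|^{-2s\kappa_H}$ times that of $g_0$, so $\operatorname{tr}B=-2\sum\kappa_H\log|\alpha_H|+O(1)$. Together with \eqref{hessian} and Proposition \ref{inequality}, this yields
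\begin{equation}\label{loglip}
|B|+|\nabla^s\xi|\leq C\log(C/\delta).
\end{equation}
By \eqref{bounds}, we may replace $\delta$ here by any of the functions $\rho_{s'}$.

Fix $s>0$ and a point $x$ with $\rho=\rho_s(x)$ small. Let $\sigma\colon[0,\rho]\to V$ be a shortest segment from the hyperplanes to $x$, so that $\rho_s(\sigma(r))=r$. In the chart \eqref{product} at $\sigma(0)$ the segment is radial, with $u$ constant. Rotating the $j$-th factor moves $\sigma(r)$ along a circle of length $O(r)$ on which $\rho_s=r$. The holonomy of this circle is a scalar different from $1$ on that factor. By \eqref{loglip}, the $j$-th component of $\xi(\sigma(r))$ therefore tends to $0$ with $r$. Integrating \eqref{loglip} along $\sigma$ gives
\[
|\langle\xi(x),\sigma'(\rho)\rangle|\leq C\rho\log(C/\rho).
\]
Again by \eqref{loglip}, the derivative of the length of $\sigma$ with respect to $s$ has the same bound.

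Consequently, along a trajectory, the continuous function $\rho(s)=\rho_s(x(s))$ satisfies
\[
\rho(s')\leq\rho(s)+C|s'-s|\,\rho(s)\log(C/\rho(s))+o(|s'-s|)
\]
as $s'\to s$ from either side. So $\log\log(C/\rho(s))$ is Lipschitz where $\rho(s)$ is small, and $\rho(s)$ cannot tend to $0$.
\end{proof}

Let $\Psi_s$ be the flow of $\xi$ from time $s_0$, lifted to the universal cover. Let $\hat g_s$ be the restriction of $\frac{1-s}{1-s_0}\Psi_s^*g_s$ to $\{N_{s_0}=1\}$. Since $(1-s)N_s$ is preserved, the completion of $\hat g_s$ is $Y_s$. For a tangent vector whose image under $\Psi_s$ is $v$,
\[
\partial_s\log\hat g_s=\frac{\Re\partial N_s(v\circ v)}{g_s(v,v)}-\frac1{1-s}.
\]
Proposition \ref{inequality} gives the first assertion. For the second, write $v=v_0+biR$ with $v_0$ horizontal and $b$ real. Then
\[
\partial N_s(v\circ v)=\partial N_s(v_0\circ v_0)-\frac{b^2N_s}{1-s}.
\]
By Lemma \ref{horizontal}, $\partial_s\log\hat g_s\leq C-1/(1-s)$ for $s\geq\frac12$, and we integrate.
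\end{proof}

\begin{proof}[Proof of Theorem \ref{ram}]
We use induction on $n$. For $n=1$, the space is the cone over a line. Let $n\geq2$. The local fundamental group at $p\neq0$ injects into $\pi_1(M)$, as one sees by forgetting the hyperplanes that miss $p$. By \eqref{product}, away from its apex $X_s$ is thus locally a product of a Euclidean space and of cones of smaller dimension. So $Y_s$ is locally $\CAT(1)$. By Berestovskii's theorem \cite[II.3.14]{BH} and Lemma \ref{bowditch}, it remains to show that a short loop $\gamma$ in $Y_{s_0}$ is shrinkable.

After a small homotopy, $\gamma$ is piecewise smooth and lies in the regular part. This part is simply connected, so $\gamma$ is null-homotopic through loops of bounded length. By Proposition \ref{flow}, $\gamma$ is short for every $\hat g_s$, and this fixed homotopy consists of loops of length less than $\pi$ when $s$ is close to $1$. The metrics $\hat g_s$ vary continuously in the bi-Lipschitz sense. By $(\star)$, the set of $s\in[s_0,1)$ for which $\gamma$ is shrinkable is open and closed. It is non-empty, so it contains $s_0$.
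\end{proof}

\section{Spherical and Euclidean Artin groups}

We now pass from flat cones to complex hyperbolic ones, and use them to build actions of spherical and Euclidean Artin groups.

\subsection{Complex hyperbolic cones}

Let $X$ be a product of $\C^m$ and of cones as in Theorem \ref{ram}, with apex $o$, and put $|y|=d_X(o,y)$. The flows of $R$ and $iR$ define a multiplication of points of $X$ by elements of the universal cover of $\C^*$. Let $\mathbb B(X)$ be the set $\{|y|<1\}$ with the length metric $d$ given in flat coordinates by
\[
\frac{|dy|^2}{1-|y|^2}+\frac{|\langle dy,y\rangle|^2}{(1-|y|^2)^2}.
\]
A Lipschitz curve is tangent to the stratum containing it at almost every time. So, by \eqref{product}, lengths in $X$ and in $\mathbb B(X)$ are given by the usual integrals, also for curves that meet the singular set.

\begin{lemma}\label{ball}
A small ball about $o$ in $\mathbb B(X)$ is $\CAT(-1)$.
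\end{lemma}

\begin{proof}
Put $p\cdot y=\frac12(|p|^2+|y|^2-d_X(p,y)^2)$. The function $y\mapsto-p\cdot y$ is $|p|$ times a Busemann function, so it is convex and $|p|$-Lipschitz. For $|p|,|q|<\frac12$ define
\[
D(p,q)=\max_{|\varphi|\leq\pi/2}\frac{\cos\varphi-p\cdot e^{i\varphi}q}{\sqrt{(1-|p|^2)(1-|q|^2)}} .
\]
The maximum is attained in the interior of the interval. On $\C\times X$ consider $\mathcal Q(w,y)=|y|^2-|w|^2$ and
\[
\hat D_p(w,y)=\sqrt{-\mathcal Q(w,y)}\;D(p,y/w).
\]
Locally, $\hat D_p$ is the maximum over an interval of angles $\theta$ of the convex functions $(\Re(e^{i\theta}w)-p\cdot e^{i\theta}y)/\sqrt{1-|p|^2}$. So it is locally convex.

Take a regular point $a$ with $\mathcal Q(a)=-1$ at which $\hat D_p$ is differentiable. Its $\mathcal Q$-gradient there is that of a maximizing function, so it has square at most $-1$. The derivative of $\hat D_p$ is $D$ in the direction $a$ and $0$ in the direction $ia$. Hence the part of the gradient orthogonal to $\C a$ has square at most $D^2-1$. Therefore $\arccosh D(p,\cdot)$ is $1$-Lipschitz, and $d\geq\arccosh D$ near $o$.

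Conversely, let $\varphi$ realize $D=D(q_0,q_1)$. Let $a(t)=(w(t),y(t))$, $0\leq t\leq1$, be the geodesic of $\C\times X$ between the positive multiples of $(1,q_0)$ and $(e^{i\varphi},e^{i\varphi}q_1)$ on which $\mathcal Q=-1$. Then
\[
\mathcal Q(a(t))=-(1-t)^2-t^2-2t(1-t)D,\qquad \mathcal Q(a'(t))=2D-2 .
\]
The variations $e^{i\epsilon\chi(t)}y(t)$ show that $\nu=\Re\langle y',iy\rangle$ is constant. They also show that $\frac12d_X(y(0),e^{i\epsilon}y(1))^2$ has at $\epsilon=0$ a smooth upper support function with derivative $\nu$. This function of $\epsilon$ is semiconvex, by the convexity of $-p\cdot y$, so its derivative is $\nu$. The maximality of $\varphi$ now gives $\nu=\Re\langle w',iw\rangle$. In other words, $a'$ is $\mathcal Q$-orthogonal to $ia$.

The length of $q(t)=y(t)/w(t)$ is therefore computed as for a chord in the Minkowski plane, and it equals $\arccosh D$. So $d=\arccosh D$ and $q(t)$ is a geodesic. The convexity of $\hat D_p$ along $a(t)$ says that $f=\cosh d(p,\cdot)$ satisfies $f''\geq f$ along this geodesic, parametrized by arc length. For $p=o$ this shows that the geodesic stays in the ball. For general $p$ it is the $\CAT(-1)$ inequality.
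\end{proof}

Consider a flat torsion-free connection with a parallel Hermitian form of signature $(m,1)$ and a negative vector field $R$ with $\nabla R=\Id$. The space of complex orbits of $R$ has a complex hyperbolic metric. Call a point of a partial compactification a \emph{Dunkl point} if $R$ extends to it without vanishing and Lemma \ref{linearize} identifies the connection there with a product of a trivial connection and of Dunkl connections with parameters in $(0,1)$.

\begin{corollary}\label{dunklpoint}
At a Dunkl point, the completed local universal cover of the complex hyperbolic metric is a neighbourhood of $o$ in some $\mathbb B(X)$.
\end{corollary}

\begin{proof}
The factors are orthogonal, and the form is definite on each Dunkl factor. The field $R$ is the sum of the radial fields of the Dunkl factors and of a position vector $u\neq0$ on the trivial factor. By continuity, the square of $u$ is non-positive on an open subset of the trivial factor, hence negative there. So all Dunkl factors are positive. Normalizing the negative coordinate of $u$ to be $1$ gives the result.
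\end{proof}

The local fundamental group at a Dunkl point is a pure spherical Artin group. The stabilizers of nearby points are its parabolic subgroups, as Definition \ref{def:stratified} requires. If these local groups inject into the global one, the completed universal cover has the local models of Corollary \ref{dunklpoint}. If, moreover, every point of the completion is covered by such a model, then the completion is simply connected, since loops can be pushed into the regular part. It is then $\CAT(-1)$ by the Cartan--Hadamard theorem \cite[II.4.1]{BH}.

\begin{theorem}\label{spherical}
Let $A$ be irreducible and spherical, of rank $n\geq2$. Then $A$ is commensurable with $G\times\Z$, where $G$ has a cocompact stratified action on a complete $\CAT(-1)$ space. Each point stabilizer is a retract of $G$ and a pure spherical Artin group of rank less than $n$.
\end{theorem}

\begin{proof}
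Let $G=\pi_1(\mathbb P(M))$. The pure Artin group is $\pi_1(M)\cong G\times\Z$. Choose $s>1$ as in Theorem \ref{CHL}, so close to $1$ that all the numbers $s\kappa^{(j)}$ are less than $1$. Then every point of $V\setminus\{0\}$ is a Dunkl point. Given $p\neq0$, choose $H$ not containing $p$ and identify $\mathbb P(M)$ with $M\cap\{\alpha_H=1\}$. Forgetting the hyperplanes that miss $p$ retracts $G$ onto the local group at $p$. The preceding discussion now applies to the completed universal cover of $\mathbb P(M)$.
\end{proof}

\subsection{Euclidean types \texorpdfstring{$D$ and $E$}{D and E}}

Let $\mathcal P$ be the class of groups having a finite index subgroup that embeds in a spherical Artin group. It is closed under subgroups, finite products and commensurability. It contains $\Z$ and, by \cite{KP}, the Artin groups of type $\tilde A_r$.

\begin{theorem}\label{euclidean}
An Artin group of type $\tilde D_n$ or $\tilde E_n$ is commensurable with a group $G$ that has a stratified action on a complete $\CAT(-1)$ space $Z$ such that:
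\begin{itemize}
\item[(i)] for every $z\in Z$ there is a homomorphism from the normalizer $N_G(G_z)$ to a group in $\mathcal P$ which is injective on $G_z$;
\item[(ii)] there is a proper continuous function $\ell\colon Z/G\to[0,\infty)$ such that the stabilizers of the components of $\{\ell>1\}\subseteq Z$ belong to $\mathcal P$.
\end{itemize}
\end{theorem}

Consider the root system of type $D_n$ or $E_n$, with $(\alpha,\alpha)=2$, in its complexified span $\hh$. Write $\alpha(x)=(\alpha,x)$. Let $\alpha_i$ and $\omega_i$ be the simple roots and fundamental weights, $\Lambda$ the weight lattice, and $b$ the branch node. In this subsection $M$ is the complement in $\hh$ of the \emph{walls} $\alpha(x)\in2\pi i\Z$, and $G=\pi_1(M/2\pi i\Lambda)$. This group is commensurable with the Euclidean Artin group \cite{vdL}.

Let $a=|\omega_b|^2$, which is $n-2,6,12,30$ for $D_n,E_6,E_7,E_8$. On $M\times\C$, with last coordinate $\tau$, define $\nabla_vw=\partial_vw+v*w$, where $\partial_\tau$ is the unit of the commutative product $*$ and, for $v,w\in\hh$,
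\[
v*w=-\frac k2\sum_{\alpha>0}\alpha(v)\alpha(w)\coth\frac{\alpha(x)}2\;\alpha-ak^2(v,w)\,\partial_\tau .
\]
By \cite[Section 4]{HL}, see also \cite{Shen}, this connection is flat. For all small $k>0$ it has a parallel Hermitian form of signature $(n,1)$ for which $R=\partial_\tau$ is negative, and the resulting complex hyperbolic metric on $M$ is invariant under the Weyl group and $2\pi i\Lambda$. Fix such a small $k$, and let $Z$ be the completed universal cover of $M$.

For a fundamental weight $\omega$, let $T_\omega$ be the limit of the operator $v\mapsto\omega*v$ when $\Re\alpha(x)\to+\infty$ for all roots with $\alpha(\omega)>0$.

\begin{lemma}\label{residues}
The operator $T_{\omega_b}$ is not diagonalizable. If $\omega$ belongs to the end of a leg with $d$ nodes (not counting $b$), then for some $c>0$ the operator $T_\omega$ is diagonalizable, with eigenvalue $-kc$ of multiplicity $n$ and eigenvalue $-k(c+d)$ of multiplicity $1$.
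\end{lemma}

\begin{proof}
Let $r_j$ be the number of roots with $\alpha(\omega)=j\geq1$, and let $p=\sum j^3r_j/(2|\omega|^2)$. By symmetry under the stabilizer of $\omega$, the operator preserves $\langle\omega,\partial_\tau\rangle$ and $\omega^\perp$. On the first space it is not scalar, and its characteristic polynomial is $y^2+kpy+ak^2|\omega|^2$.

For $\omega_b$, the numbers $r_j$ are
\[
\bigl(4(n-2),\tbinom{n-2}2\bigr),\quad(18,9,2),\quad(24,18,8,3),\quad(30,30,20,15,6,5).
\]
In each case $p=2a$, so there is a double root.

For an end node, the stabilizer acts irreducibly on $\omega^\perp$, so $T_\omega$ is a scalar $-kc$ there. Taking traces gives $p+(n-1)c=\sum jr_j$. The values are as follows.
\[
\begin{array}{c|c|c|c|c|c}
&d&(r_j)&|\omega|^2&p&c\\\hline
D_n&n-3&2n-2&1&n-1&1\\
D_n&1&n(n-1)/2&n/4&n-1&n/2-1\\
E_6&2&16&4/3&6&2\\
E_6&1&20,1&2&7&3\\
E_7&3&27&3/2&9&3\\
E_7&2&32,1&2&10&4\\
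E_7&1&35,7&7/2&13&6\\
E_8&4&56,1&2&16&6\\
E_8&2&64,14&4&22&10\\
E_8&1&56,28,8&8&31&15
\end{array}
\]
In every row $p=2c+d$ and $a|\omega|^2=c(c+d)$.
\end{proof}

We now construct charts at infinity. In each leg choose a segment, possibly empty, that starts at the end node, and let $I$ be the union of the three segments. Numbering a segment $1,\dots,r$ from the end, put $e_1=\omega_1$ and $e_{i+1}=s_ie_i=e_i-\alpha_i$, where $s_i$ is the simple reflection. Write
\[
x=w-\sum_{i\in I}(\log z_i)\,e_i,\qquad \tau=\tau'-k\sum_{i\in I}c_i\log z_i .
\]
Here $w$ lies in the span of the $\omega_j$ with $j\notin I$, and $c_i$ is the constant of Lemma \ref{residues} for the leg containing $i$.

For $i,j$ in one segment, the root $\alpha=e_i-e_j$ has $e^{\alpha(x)}=z_j/z_i$. Every other positive root $\beta$ stays positive under $s_1\cdots s_{i-1}$, so $\beta(e_i)\geq0$ for all $i\in I$. Thus $e^{-\beta(x)}$ is holomorphic in $(z,w)$, and it vanishes at $z=0$ unless $\beta$ is orthogonal to all the $e_i$. Near a point $(0,w_0)$, the quotient of $M$ by the lattice $2\pi i\sum\Z e_i$ is therefore the complement of the hyperplanes
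\begin{equation}\label{localwalls}
z_i=0,\qquad z_i=z_j,\qquad\beta(w)=\beta(w_0).
\end{equation}
Here $i,j$ lie in one segment, and $\beta$ runs over the roots orthogonal to all $e_i$ with $\beta(w_0)\in2\pi i\Z$. The case $I=\varnothing$ covers the points of $\hh$.

\begin{lemma}\label{charts}
The points $(0,w_0,\tau')$ are Dunkl points.
\end{lemma}

\begin{proof}
Put $\partial_i=\partial/\partial z_i$ and $\theta_i=z_i\partial_i=-e_i-kc_i\partial_\tau$. The weight $e_i$ is conjugate to the end weight of its leg. By Lemma \ref{residues}, at a generic point of $z_i=0$ multiplication by $\theta_i$ has rank one and trace $kd$. Its image is spanned by $\theta_i*\partial_\tau=\theta_i$. It follows that the only Christoffel symbols with a pole along $z_i=0$ are those of
\[
\nabla_{\partial_i}\partial_i=(\theta_i*\theta_i-\theta_i)/z_i^2,
\]
and that this pole is simple. The terms of $\theta_i*\theta_i$ are holomorphic combinations of the $\theta_j$ and of the coordinate fields of $(w,\tau')$, except for
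\[
-\frac k2\,\frac{z_j+z_i}{z_j-z_i}\,(\theta_j-\theta_i),\qquad j\neq i\text{ in the segment of }i .
\]
Expanding in $z_i$, we find that the polar part is $-n_i/z_i$, where $n_i$ is holomorphic near $(0,w_0)$ and takes there the value
\[
(1-kd)\,\partial_i+k\sum_{j\neq i}\partial_j+m .
\]
The vector $m$ lies in the $(w,\tau')$ directions. By symmetry it is the same for all $i$ in the segment.

The formula for $*$ shows that the other poles also have the form required in Lemma \ref{linearize}. The vector attached to the equation $z_j-z_i$ is $k(\partial_j-\partial_i)$, and the one attached to $\beta$ is the holomorphic field $k\beta$. After subtracting the polar parts, no pole is left in codimension one, so the remainder is holomorphic.

The connection $\bar\nabla$ is flat, so residues from different irreducible components of \eqref{localwalls} commute. This means that $\alpha_H(n_{H'})=0$ when $H,H'$ lie in different components. Within a component, the vectors $n_H$ span a space whose dimension is the rank. Hence $\bar\nabla$ is a product. A segment with $r\leq d$ nodes contributes a Lauricella system with unnormalized masses $1-(d+1)k,k,\dots,k$, whose parameter is $1-(d+1-r)k$. An irreducible system of roots $\beta$ contributes its reflection arrangement, with parameter $k$ times the Coxeter number. All parameters lie in $(0,1)$ because $k$ is small.
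\end{proof}

\begin{proof}[Proof of Theorem \ref{euclidean}]
At a point $(0,w_0)$, let $\mathcal A'$ consist of all walls of the roots $e_i-e_j$ and of the finitely many walls $\beta(x)=\beta(w_0)$ in \eqref{localwalls}. Let $M'\supseteq M$ be the complement of $\mathcal A'$. The quotient of $M'$ by $2\pi i\sum\Z e_i$ is the complement of the linear arrangement \eqref{localwalls}. So the local group $Q$ maps isomorphically onto its fundamental group. In particular $Q$ injects into $G$.

For $x\in\hh$, choose an element $v$ of the Weyl group with $v^{-1}\Re x$ dominant, and put $\ell(x)=\alpha_b(v^{-1}\Re x)$. Where $\ell>0$, the weight $\omega(x)=v\omega_b$ is well defined and locally constant. In the charts, $\ell$ depends only on $w$ for small $z$, so it extends continuously. Up to the Weyl group and $2\pi i\Lambda$, every sequence with $\ell$ bounded subconverges in a chart. Indeed, make the real parts dominant, and in each leg end the segment at the last node $r$ with $\Re\alpha_r\to\infty$.

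To see that the charts cover $Z$, we must therefore exclude a path of finite length along which $\ell\to\infty$. On such a path $\omega=\omega(x)$ is eventually constant. The half-plane $\{x+t\omega:\Re t>-\ell(x)\}$ lies in $M$, and the segment from $x$ to $x+2\pi i\omega$ determines one element $g\in G$ along the whole path. By the Schwarz lemma, the holonomy of $g$ moves the image of $x$ in the complex ball by $O(1/\ell(x))$. So it fixes the limit point of the developed path, and is diagonalizable. On the other hand, on the half-plane the connection has a regular singular point at $e^{-t}=0$, which is non-resonant because $k$ is small. Its monodromy is thus conjugate to $\exp(\pm2\pi iT_{\omega_b})$. This contradicts Lemma \ref{residues}.

Hence $Z$ is $\CAT(-1)$, the action is stratified, and $\ell$ is proper on $Z/G$.

(i) The group $H_1(M)$ is free abelian on the walls, and the image of $Q\cap\pi_1(M)$ is spanned by $\mathcal A'$. So $N_G(Q)$ projects into the group $\Lambda'\leq2\pi i\Lambda$ of translations that preserve $\mathcal A'$. Forgetting the other walls gives a homomorphism $N_G(Q)\to\pi_1(M'/\Lambda')$ which is injective on $Q$. Now $M'$ is an orthogonal product of a vector space, the complement of a finite reflection arrangement, and complements of affine arrangements of type $A$. The group $\Lambda'$ acts trivially on the second factor, and by translations in the weight lattices on the last ones. Projecting to the factors and to $\Lambda'$ shows that $\pi_1(M'/\Lambda')\in\mathcal P$.

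(ii) The set $\{\ell>1,\ \omega(x)=\omega\}$ meets each complex line parallel to $\omega$ in a half-plane, and it only meets walls of roots orthogonal to $\omega$. Let $M''$ be the complement of these walls. The stabilizer of a component of $\{\ell>1\}\subseteq Z$ is then isomorphic to $\pi_1(M''/2\pi i\Lambda)$, through the map that forgets the other walls. The roots orthogonal to $\omega_b$ form three systems of type $A$, so this group is in $\mathcal P$ as in (i).
\end{proof}

\section{The Artin complex}

We turn to the remaining Euclidean types and to the indefinite case. For $T\subseteq S$, the \emph{Artin complex} $\Sigma_T$ is the projectivization of
\[
\bigl(A_T\times\R_{\geq0}^T\bigr)/\sim,\qquad(g,x)\sim(g',x)\iff g^{-1}g'\in A_{J(x)},
\]
where $J(x)=\{t:x_t=0\}$. It is a simplicial complex, and the link of a face with $J(x)=J$ is $\Sigma_J$. It is simply connected if $|T|\geq3$ \cite{CMV}, and it is a tree if $T=\{a,b\}$ with $m_{ab}=\infty$.

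Put $C_\mu=\mu\,\Id-c_T$. For $\mu>\lambda_T$, the inner product $x^{\mathsf t}C_\mu^{-1}x$ makes each chamber a spherical simplex whose normals have Gram matrix $C_\mu$. Call the resulting complex $\Sigma_T(\mu)$. Its links are the $\Sigma_J(\mu)$. For spherical $T$, the complex $\Sigma_T(2)$ is the spherical Deligne complex of \cite{CD}.

\begin{proposition}\label{links}
If $\mu\geq2$ and $\mu>\lambda_T$, then $\Sigma_T(\mu)$ is $\CAT(1)$.
\end{proposition}

\begin{proof}
Suppose first that $\mu=2$, with $T$ irreducible. The space $X_0$ is the union of the closed lifts of the sets $\R^T+iK$, where $K$ is an open Weyl chamber. These lifts are indexed by $A_T$, and their purely imaginary parts form the cone over $\Sigma_T(2)$; see \cite[Section 7]{All}. Taking imaginary parts is a $1$-Lipschitz retraction of $X_0$ onto this cone. The cone is thus convex, and Theorem \ref{ram} applies.

In general we use induction on $|T|$. A reducible $T$ gives a spherical join, so let $T$ be irreducible with $|T|\geq2$. By induction $\Sigma_T(\mu)$ is locally $\CAT(1)$. Let $L(\mu)$ be the infimum of the lengths of its non-shrinkable loops, and suppose that $L(\mu_1)<2\pi$. By $(\star)$, $L$ is continuous wherever it is less than $2\pi$. There it is attained by a closed geodesic, of length twice the injectivity radius \cite[II.4--5]{BH}.

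Fold this geodesic into one chamber. We get a unit speed loop $x(t)\geq0$ that satisfies $x''=-x$, except at finitely many times $t_i$ where $x'$ jumps by a vector $p_i$. Let $J=J(x(t_i))$. The $J$-coordinates of $p_i$ are non-negative. By first variation, $p_i$ is orthogonal to the face containing $x(t_i)$, so $C_\mu^{-1}p_i$ is supported on $J$. The inverses of $C_\mu$ and of its principal submatrices have non-negative entries. Hence $C_\mu^{-1}p_i\geq0$ and $y=C_\mu^{-1}x\geq0$. With $|\cdot|$ the standard norm, the derivative with respect to $\mu$ of the length of this fixed loop is
\begin{equation}\label{variation}
\frac12\oint\bigl(|y|^2-|y'|^2\bigr)\,dt=\frac12\sum_iy(t_i)^{\mathsf t}C_\mu^{-1}p_i\geq0 .
\end{equation}
So $L$ does not increase as $\mu$ decreases from $\mu_1$. If $T$ is spherical we reach $\mu=2$, a contradiction.

Suppose that $\lambda_T\geq2$, and put $\varepsilon=\mu-\lambda_T$. Let $u>0$ be the unit Perron vector of $c_T$. Then $C_\mu^{-1}=\varepsilon^{-1}uu^{\mathsf t}+O(1)$, and the bounded term is uniformly positive definite on $u^\perp$. Since $x\geq0$ is a unit vector for $C_\mu^{-1}$, we have $|x|=O(\sqrt\varepsilon)$ and $(u^{\mathsf t}x)^2=\varepsilon+O(\varepsilon^2)$. Hence $|y|^2\geq\varepsilon^{-1}-O(1)$. Since $x'$ is a unit vector orthogonal to $x$, we have $|x'|=O(1)$ and $u^{\mathsf t}x'=O(\varepsilon)$, so $|y'|=O(1)$. Thus \eqref{variation} is at least $(\frac1{2\varepsilon}-C)L(\mu)$, and $L(\mu)=O(\sqrt\varepsilon)$.

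As $\varepsilon\to0$, the rescaled complexes $\varepsilon^{-1/2}\Sigma_T(\mu)$ converge in the bi-Lipschitz sense to a piecewise Euclidean metric on $\Sigma_T$ with links $\Sigma_J(\lambda_T)$. This metric is $\CAT(0)$, by induction and simple connectivity. So for small $\varepsilon$ our geodesic contracts through loops of length $O(\sqrt\varepsilon)$, again a contradiction.
\end{proof}

\begin{theorem}\label{artincomplex}
If $A$ is Euclidean, then $\Sigma_S$ is $\CAT(0)$ for the metric of the Coxeter simplex. If $A$ is indefinite, then $\Sigma_S$ has an invariant $\CAT(-1)$ metric in which the chambers are compact hyperbolic simplices.
\end{theorem}

\begin{proof}
In the Euclidean case the links are the $\Sigma_J(2)$. In the indefinite case, the Perron--Frobenius theorem allows us to choose $\mu$ with $2<\mu<\lambda_S$ and $\mu>\lambda_T$ for all $T\subsetneq S$. Then $\mu\,\Id-c_S$ has signature $(|S|-1,1)$, its off-diagonal entries are non-positive, and its proper principal submatrices are positive definite. It is therefore the Gram matrix of a compact hyperbolic simplex, and the links of the resulting complex are the $\Sigma_J(\mu)$. In both cases we conclude by Proposition \ref{links} and the link condition \cite[II.5]{BH}.
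\end{proof}

The point stabilizers of $\Sigma_S$ are the proper parabolic subgroups, and the action is cocompact and stratified. The next corollary is an argument of Crisp \cite{Cr}.

\begin{corollary}\label{folding}
The Artin groups of types $\tilde B_n,\tilde C_n,\tilde F_4,\tilde G_2$ embed in those of types $\tilde D_{n+1},\tilde D_{n+2},\tilde E_6,\tilde D_4$, respectively.
\end{corollary}

\begin{proof}
Each first diagram is obtained by folding the second along an automorphism $\sigma$. Sending an orbit to the product of its generators defines a homomorphism $A'\to A$, and an equivariant map from the Artin complex $\Sigma'$ to the fixed set $\Sigma^\sigma$. For an invariant spherical $J$, the folded group maps isomorphically onto $A_J^\sigma$ \cite{Cr}. Every invariant coset of a standard parabolic subgroup of $A_J$ contains a fixed element: multiply it by a large power of the Garside element and take its least positive element. So $\Sigma'\to\Sigma^\sigma$ is bijective on stars of vertices, and is a covering. By Theorem \ref{artincomplex}, $\Sigma^\sigma$ is convex, so the covering is trivial. Since $A'$ acts freely on chambers, it embeds in $A$.
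\end{proof}

\begin{lemma}\label{retraction}
For every $T\subseteq S$, some finite index subgroup of $N_A(A_T)$ retracts onto $A_T$.
\end{lemma}

\begin{proof}
By \cite{vdL}, $A=\pi_1(M_S/W)$. Here $M_S$ is the set of complex linear forms on the root space that vanish on no root and have imaginary part in the interior of the Tits cone. Let $W'\leq W$ be the pointwise stabilizer of the simple roots in $T$. Restriction of forms gives a map $M_S/(W_T\times W')\to M_T/W_T$. It induces a retraction of the preimage of $W_T\times W'$ in $A$ onto $A_T$. Finally, $W_T\times W'$ has finite index in $N_W(W_T)$, because this normalizer is generated by $W_T$ and by elements that permute the simple roots in $T$ \cite{BrH}.
\end{proof}

\section{Acylindrical hyperbolicity of subgroups}\label{sec:subgroups}

In this section we study a subgroup through its action on one of the spaces above. We write $\Fix(F)$ for the pointwise stabilizer in $G$ of a set $F$.

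\begin{lemma}\label{stabilizers}
For a stratified action on a $\CAT(0)$ space, the pointwise stabilizer of a non-empty set is the stabilizer of a point. Chains of such subgroups have bounded length.
\end{lemma}

\begin{proof}
By Definition \ref{def:stratified}, the parabolic subgroups of $G_z$ are the stabilizers of the points near $z$. Given $z,z'$, choose consecutive points $z=z_0,\dots,z_m=z'$ on the geodesic between them so that, for each $i$, one of $z_i,z_{i+1}$ lies in the ball $B$ of the other. Then one of $G_{z_i},G_{z_{i+1}}$ is parabolic in the other. By Theorem \ref{parabolic} and induction, $G_{z_0}\cap\dots\cap G_{z_i}$ is parabolic in $G_{z_i}$. Geodesics are unique, so for $i=m$ this group is $G_z\cap G_{z'}$. Both statements now follow from Theorem \ref{parabolic} applied to $G_{z'}$.
\end{proof}

Applied to Theorem \ref{artincomplex}, this argument (compare \cite{CMV}) deduces the intersection property for an irreducible non-spherical $A$ from the same property for its proper parabolic subgroups. Likewise, a finite subgroup of $A$ fixes a point of $\Sigma_S$. So both statements quoted from \cite{OA1,OA2} follow from the spherical case by induction on the rank.

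\begin{proposition}\label{action}
Let $G$ have a stratified action on a complete $\CAT(-1)$ space $Z$, and let $H\leq G$. Then one of the following holds.
\begin{itemize}
\item[(a)] $H$ fixes a point.
\item[(b)] There is a geodesic ray $c$ that eventually leaves every compact subset of $Z/G$, with $d(c(t),hc(t))\to0$ for all $h\in H$.
\item[(c)] $H$ normalizes a point stabilizer $Q$, and $H/(H\cap Q)$ is virtually cyclic or acylindrically hyperbolic.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose first that $H$ has no loxodromic element and fixes no point. Its orbits are then unbounded. By Gromov's classification of actions on hyperbolic spaces, $H$ fixes a point at infinity and preserves its horospheres. A ray $c$ to this point satisfies $d(c(t),hc(t))\to0$ for all $h\in H$.

If (b) fails, there are $t_j\to\infty$ and points $z_j$ in one orbit with $d(c(t_j),z_j)\to0$. Each $h\in H$ then fixes $z_j$ for all large $j$. So $H$ lies in the increasing union of the groups $\Fix\{z_j:j\geq m\}$. By Lemma \ref{stabilizers} this union is a point stabilizer, a contradiction.

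Suppose now that $H$ has loxodromic elements. For such an element $h$, let $L_h$ be its axis and $Q_h=\Fix(L_h)$. By Lemma \ref{stabilizers}, $Q_h=\Fix(F_h)$ for a finite set $F_h\subseteq L_h$. We will use that for every finite set $F$ there is $\delta(F)>0$ such that an element moving each point of $F$ by less than $\delta(F)$ fixes $F$. Choose $h$ with $Q=Q_h$ minimal.

\begin{claim}\label{normalized}
$H$ normalizes $Q$.
\end{claim}

\begin{proof}[Proof of Claim \ref{normalized}]
Let $L$ be a line sharing an endpoint with $L_h$. Asymptotic rays converge, so $L$ passes within $\delta(F_h)/3$ of every point of $h^mF_h$ for a suitable $m$. Since $\Fix(h^mF_h)=Q_h$, there is a finite set $F\subseteq L$ with $\Fix(F)\leq Q_h$. The same holds for any loxodromic element.

Let $h'$ be a conjugate of $h$ in $H$. If the two axes share an endpoint, we get $Q_h=Q_{h'}$. Otherwise let $L$ join the repelling point of $h'$ to the attracting point of $h$, and choose a finite set $F\subseteq L$ with $\Fix(F)\leq Q_h\cap Q_{h'}$. For large $m$ the element $u=h^mh'^m$ is loxodromic, and its endpoints tend to those of $L$. So its axis passes arbitrarily close to the points of $F$, and $Q_u\leq Q_h\cap Q_{h'}$. Minimality gives $Q_h\leq Q_{h'}$. As this holds for every conjugate $h'$, the claim follows.
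\end{proof}

The group $H/(H\cap Q)$ therefore acts on the fixed set of $Q$, which is convex and contains $L_h$. Let $c$ parametrize $L_h$, let $\delta=\delta(F_h)$, and fix $r>0$. Take $m$ large, and let $g\in H$ move both $c(-m)$ and $c(m)$ by at most $r$. By the $\CAT(-1)$ inequality, there is $\tau_g$ with $|\tau_g|\leq r+1$ such that
\[
d\bigl(gc(t),c(t+\tau_g)\bigr)<\delta/4\qquad\text{whenever }c(t)\in F_h .
\]
If $|\tau_g-\tau_{g'}|<\delta/4$, then $g^{-1}g'\in Q$. So these elements $g$ lie in finitely many cosets of $H\cap Q$. This is the WPD condition for the image of $h$, and (c) follows from \cite[Theorem 1.2]{Os}.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Every subgroup of an Artin group has a finite index subgroup which is a subdirect product of finitely many groups, each of them infinite cyclic or acylindrically hyperbolic.
\end{theorem}

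\begin{proof}
Call a group \emph{good} if all its subgroups satisfy the conclusion; the trivial group counts as the empty product. Acylindrical hyperbolicity passes to finite index subgroups. So good groups are closed under subgroups, finite products and commensurability.

Consider case (c) of Proposition \ref{action}. Suppose that a finite index subgroup $H_0\leq H$ has a homomorphism $\pi$ to a good group which is injective on $H_0\cap Q$. Then $H_0$ is a subdirect product of $H_0/(H_0\cap Q)$ and $\pi(H_0)$, so $H$ satisfies the conclusion. We apply this three times.

\emph{Spherical Artin groups are good.} We use induction on the rank, and we may assume that the group is irreducible of rank at least $2$. Take the action of Theorem \ref{spherical}. Case (b) does not occur, because the action is cocompact. The point stabilizers are good by induction and are retracts, which settles (a) and (c). In particular, all groups in $\mathcal P$ are good.

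\emph{Euclidean Artin groups are good.} Type $\tilde A_n$ lies in $\mathcal P$. By Corollary \ref{folding}, it remains to treat the group $G$ of Theorem \ref{euclidean}. Part (i) of that theorem settles (a) and (c). In case (b) we have $\ell(c(t))\to\infty$. As $\ell$ is proper on $Z/G$, the point $c(t)$ eventually stays at a definite distance from $\{\ell\leq1\}$. So $H$ preserves the component of $\{\ell>1\}$ that contains the end of $c$, and part (ii) applies.

\emph{All Artin groups are good.} By induction on the rank we may assume that $A$ is indefinite and that its proper parabolic subgroups are good. Take the action of Theorem \ref{artincomplex}. Case (a) is the inductive hypothesis, case (b) does not occur, and Lemma \ref{retraction} settles (c).
\end{proof}

\begin{corollary}\label{alternative}
Let $H$ be a subgroup of an Artin group which is not virtually cyclic. Then $H$ has a finite index subgroup $H_0$ such that either
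\begin{itemize}
\item[(i)] $H_0$ has non-trivial normal subgroups $N_1,N_2$ with $N_1\cap N_2=1$; or
\item[(ii)] $H_0$ is acylindrically hyperbolic.
\end{itemize}
Only one of the two cases can occur for a given $H$.
\end{corollary}

\begin{proof}
Take $H_0\leq K_1\times\dots\times K_m$ as in Theorem \ref{main}, with $m$ minimal. If $m=1$ we have (ii). If $m\geq2$, then $N_i=H_0\cap K_i$ is non-trivial for each $i$, since otherwise $K_i$ could be omitted. This gives (i).

Artin groups are torsion-free, so the subgroups in (i) are infinite, and both conditions pass to finite index subgroups. They are incompatible by \cite[Theorem 3.7]{MO}.
\end{proof}

\begin{corollary}\label{irreducible}
Let $A$ be indefinite. A subgroup $H\leq A$ which normalizes no proper non-trivial parabolic subgroup is cyclic or acylindrically hyperbolic. In particular, $A$ is acylindrically hyperbolic.
\end{corollary}

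\begin{proof}
Apply Proposition \ref{action} to $\Sigma_S$. In case (a) the group $H$ is trivial, and case (b) does not occur. In case (c) we have $Q=1$, and a torsion-free virtually cyclic group is cyclic. Finally, $A$ is not cyclic, and no proper non-trivial parabolic subgroup is normal in it, because $W$ is irreducible.
\end{proof}

\end{document}
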